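\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\CC{\mathbb C}\def\RR{\mathbb R}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}\def\PP{\mathbb P}
\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cU{\mathcal U}\def\cO{\mathcal O}
\def\bM{\mathbf M}\def\bH{\mathbf H}\def\bE{\mathbf E}\def\bI{\mathbf I}
\def\bJ{\mathbf J}\def\bD{\mathbf D}\def\fa{\mathfrak a}\def\eps{\varepsilon}
\DeclareMathOperator{\MA}{MA}\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\DF}{DF}\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\theoremstyle{definition}
\newtheorem{dfn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}

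\title{Smoothing singular CSCK varieties and K-polystability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Given a complex surface with singularities of class $T$ and an orbifold K\"ahler metric of constant scalar curvature, we determine which nearby K\"ahler classes on its $\QQ$-Gorenstein smoothings contain such a metric. All of them do if there is no holomorphic vector field. In general the criterion is K-polystability with respect to special degenerations. No non degeneracy is required of the smoothing. For polarized smoothings we prove the same criterion in every dimension, and for log terminal singularities.

We also show that on a smoothable log terminal variety, the minimizers of the K-energy are smooth on the regular part and unique up to automorphisms.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a compact complex surface with singularities of class $T$, and suppose that a class $\Omega_0$ on $X$ contains an orbifold K\"ahler metric of constant scalar curvature (CSCK). By gluing ALE spaces to $X$, Biquard and Rollin \cite{BR} obtained CSCK metrics on its $\QQ$-Gorenstein smoothings, along a path of K\"ahler classes tending to $\Omega_0$.

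Their theorem has two hypotheses. First, the path must be non degenerate, so that a single smooth ALE space bubbles off at each singular point. This excludes, for instance, a polarized smoothing $uv=\prod(w-c_i(t))$ whose roots collide at different speeds. Second, $X$ must have no holomorphic vector field. They ask whether the second hypothesis can be replaced by a K-stability condition, and whether the result extends to orbifolds of higher dimension.

We remove the first hypothesis and answer both questions, the latter for polarized smoothings. The method is variational and uses no model for the bubbles.

\subsection{CSCK metrics}
A \emph{$\QQ$-Gorenstein deformation} of $X=X_0$ is a proper flat map $\cX\to S$ onto a reduced germ $(S,0)$, such that a multiple of $K_{\cX/S}$ is Cartier. We write $G(X)$ for the identity component of the group of automorphisms of $X$ acting trivially on the Albanese torus of a resolution. It is a linear algebraic group \cite{Fu}, trivial if $X$ has no holomorphic vector field.

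Let $X$ be a surface as above. If $X_t$ is smooth or has only rational double points, let $\widehat X_t$ be its minimal resolution. Then $H^2(\widehat X_t,\RR)$ is the sum of $H^2(X,\RR)$ and of the cohomology of the Milnor fibers. On the latter the intersection form is definite, so it makes sense to say that a class on $\widehat X_t$ is close to $\Omega_0$.

\begin{theointro}\label{th:A}
Consider the following data:
\begin{itemize}
\item a compact surface $X$ with singularities of class $T$, and a class $\Omega_0$ containing an orbifold CSCK metric;
\item a $\QQ$-Gorenstein deformation $\cX\to S$ of $X$.
\end{itemize}
If $G(X)$ is trivial, then every K\"ahler class $\Omega$ on $\widehat X_t$, with $(t,\Omega)$ close enough to $(0,\Omega_0)$, contains a CSCK metric.
\end{theointro}

This contains the three existence theorems for CSCK metrics in \cite{BR}. The closest later result is due to Pan, T\^o and Trusiani \cite{PTT}. They prove that coercivity of the K-energy is open in one parameter $\QQ$-Gorenstein families with log terminal (klt) singularities, for classes induced by a form on the total space. Theorem~\ref{th:A} also allows classes which are nonzero on the vanishing cycles. For resolutions of a fixed variety, see \cite{BJT}.

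When $G(X)$ is nontrivial the K-energy is not coercive, and a stability condition appears.

\begin{dfn}
Let $Y$ be a projective klt variety with an ample real class $\Omega$. A \emph{special degeneration} of $(Y,\Omega)$ is a $\QQ$-Gorenstein test configuration with klt central fiber, polarized by a relatively ample $\RR$-line bundle. We call $(Y,\Omega)$ \emph{specially K-polystable} if every special degeneration has Donaldson--Futaki invariant $\DF\geq0$, with equality only if its central fiber is isomorphic to $Y$.
\end{dfn}

Here $\DF$ is defined by the usual intersection formula, see \cite{BHJ}. K-polystability implies special K-polystability.

\begin{theointro}\label{th:B}
With the data of Theorem~\ref{th:A}, suppose that $G(X)$ is nontrivial. Let $\Omega$ be a K\"ahler class on $\widehat X_t$, with $(t,\Omega)$ close enough to $(0,\Omega_0)$. Then $\Omega$ is an ample real class, and it contains a CSCK metric if and only if $(\widehat X_t,\Omega)$ is specially K-polystable.
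\end{theointro}

In higher dimension, a deformation of an orbifold need not be an orbifold, so we allow all klt singularities. A \emph{minimizing CSCK metric} on a klt variety is a minimizer of the K-energy among currents of finite energy in a given class. Smooth or orbifold CSCK metrics, and singular K\"ahler--Einstein metrics, are minimizing (Lemma~\ref{lem:orb}). Our orbifolds have no isotropy in codimension one.

\begin{theointro}\label{th:C}
Consider the following data:
\begin{itemize}
\item a polarized klt variety $(X,L)$ of any dimension, with a minimizing CSCK metric, for example a polarized CSCK orbifold;
\item a polarized $\QQ$-Gorenstein deformation $(X_t,L_t)_{t\in S}$ whose smooth fibers are dense in $S$.
\end{itemize}
Then the following holds for all $t$ close enough to $0$.
\begin{enumerate}
\item $(X_t,L_t)$ has a minimizing CSCK metric if and only if it is specially K-polystable. If $X_t$ is smooth, it has a CSCK metric if and only if it is K-polystable.
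\item $(X_t,L_t)$ always has a special degeneration with $\DF=0$ to a variety with a minimizing CSCK metric. If $X_t$ is smooth, its K-energy is bounded below.
\end{enumerate}
\end{theointro}

In both theorems the condition reduces to a finite dimensional one, for the action of a reductive group on an affine slice (\S\ref{sec:end}). In Theorem~\ref{th:C} it says that an orbit is closed.

For smooth $X$, Theorem~\ref{th:C} goes back to Sz\'ekelyhidi \cite{Sz} and Br\"onnle \cite{Br}; see \cite{ST} for varying classes. For anticanonically polarized Fano varieties it is contained in \cite{SSY,LWX}. Li, Wang and Zheng \cite{LWZ} obtain CSCK metrics on K-polystable rational surfaces, for classes in the controlled cone containing a metric of small Calabi energy. On an arbitrary polarized manifold, existence is equivalent to a uniform version of K-polystability \cite{Tr}. K-polystability alone does not suffice there, by the recent counterexample of Liu discussed in \cite{TZ}.

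Our metrics converge smoothly to that of $X$ away from the singularities (Remark~\ref{rmk:conv}). Unlike \cite{BR}, we do not describe the bubbles, and so we do not construct Lagrangian spheres. We do not treat smoothings which are not $\QQ$-Gorenstein.

\subsection{Singular CSCK metrics}
The proofs rest on the following result.

\begin{theointro}\label{th:D}
Let $(X,L)$ be a polarized klt variety with a polarized $\QQ$-Gorenstein smoothing. Every minimizing CSCK metric has bounded potential, and is a smooth CSCK metric on the regular part. Any two differ by an element of $G(X)$. If one exists, then $G(X)$ is reductive and $(X,L)$ is specially K-polystable.
\end{theointro}

For smooth $X$, regularity and uniqueness are known by \cite{BB,BDL,CC}. On singular varieties, one regular minimizer is constructed under a coercivity hypothesis in \cite{PTT}, and without smoothability in \cite{Liu}.

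\subsection{Organization of the paper}
Section~\ref{sec:tame} isolates the properties of a degeneration that we use. Section~\ref{sec:rep} establishes them for arbitrary K\"ahler classes on surfaces. Section~\ref{sec:est} contains the uniform estimates, and section~\ref{sec:sing} proves Theorem~\ref{th:D}. In section~\ref{sec:csck} we follow Chen's continuity path on a nearby fiber, and show that it stays bounded modulo the group $G(X)$, which moves the fiber. This gives Theorems~\ref{th:A}, \ref{th:B} and~\ref{th:C}. Section~\ref{sec:appli} returns to examples from \cite{BR}.

\section{Degenerations of K\"ahler manifolds}\label{sec:tame}

We write $dd^c=i\partial\bar\partial$, and identify a line bundle with the class of its curvature. On a singular space, smooth functions and Hermitian forms are locally restricted from some $\CC^N$, and K\"ahler forms have smooth local potentials.

Let $(X,\omega)$ be a compact connected klt K\"ahler space of dimension $n$, with regular part $X^\circ$ and volume $V=\int\omega^n$. A smooth metric on $K_X$ defines a finite measure $\mu$, locally comparable to $|\sigma\wedge\bar\sigma|^{1/m}$ for a generator $\sigma$ of $mK_X$. We normalize $\mu$ to have mass one. Its Ricci form $\rho=\Ric\mu=-dd^c\log\mu$ is smooth.

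\subsection{Tame convergence}
Let $Y$ be a compact K\"ahler manifold, $\omega\geq0$ a closed form in a K\"ahler class, $\mu$ a smooth volume form of mass one, and $\eta$ a $(1,1)$-form. For $A\geq1$, consider the conditions:
\begin{itemize}
\item[(T1)] $\pm\Ric\mu\leq A\omega$ and $V^{-1}\omega^n\leq A\mu$;
\item[(T2)] $\int e^{-\varphi/A}\mu\leq A$ for all $\omega$-psh functions $\varphi$ with $\sup\varphi=0$;
\item[(T3)] $0\leq\eta\leq A\omega$, and $\eta$ is locally the pull-back by a holomorphic map of a Hermitian metric with Chern curvature bounded by $A$.
\end{itemize}

\begin{dfn}
A sequence $(Y_j,\omega_j,\mu_j,\eta_j)$ \emph{converges tamely} to $(X,\omega,\mu)$ if:
\begin{itemize}
\item it satisfies (T1)--(T3) with a fixed $A$, and $V_j\to V$;
\item there are open embeddings into $Y_j$ of an exhaustion of $X^\circ$, under which the complex structures, $\omega_j$ and $\mu_j$ converge in $C^\infty_{loc}$ to those of $X$, and $\eta_j$ converges to a positive form.
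\end{itemize}
\end{dfn}

A compact K\"ahler manifold is the tame limit of a constant sequence.

\subsection{Families}
An \emph{admissible family} is a diagram $\cY\xrightarrow{\varpi}\cX\to S$ of proper flat families with connected klt fibers, over a reduced base, such that:
\begin{itemize}
\item $\varpi$ is bimeromorphic on each fiber;
\item $K_{\cX/S}$ is $\QQ$-Cartier and $K_{\cY/S}=\varpi^*K_{\cX/S}$;
\item near each point of $\cY$, the map $\pi:\cY\to S$ is pulled back from an algebraic $\QQ$-Gorenstein family.
\end{itemize}
The case $\cY=\cX$ is allowed. Being crepant, $Y_t\to X_t$ is an isomorphism over $X_t^\circ$. Fix Hermitian forms $\eta_\cX$, $\eta_\cY$, and a metric on $K_{\cX/S}$, which defines measures $\mu_t$.

When $S$ is a disc, estimates like the next two are proved in \cite{DGG}. We need an arbitrary base.

\begin{lemma}\label{lem:Lp}
Locally on $S$ there is $p>1$ such that $\int_{Y_t}(\mu_t/\eta_\cY^n)^p\,\eta_\cY^n$ is bounded. The factors normalizing $\mu_t$ are locally bounded above and below.
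\end{lemma}

\begin{proof}
We work with the unnormalized measures, whose mass is clearly bounded below. The statement is local on $\cY$, so we may assume that the family is algebraic and, after resolving, that $S$ is smooth.

In a local embedding write $(dz_I)^{\otimes m}=a_I\sigma$ for $|I|=n$, and let $\fa=(a_I)$. Then $\eta_\cY^n$ is comparable to $|\fa|^{2/m}\mu_t$. So we must bound $\int|\fa|^{-2\eps}\mu_t$ over compact sets, for some $\eps>0$. Shrinking $\fa$, we may assume that it vanishes exactly at the singular points of the fibers. The log canonical thresholds of $\fa$ on the fibers take finitely many values, so we can choose $\eps$ with all $(Y_t,\fa^{2\eps})$ klt. By Fatou's lemma it suffices to consider $t$ in a dense open set.

By weak toroidalization \cite[Theorem 1.1]{ADK}, after a projective modification of $S$ there is a projective modification $\widetilde\cY\to\cY$ with the following properties. The spaces $\widetilde\cY$ and $S$ are smooth, with simple normal crossing boundaries. The boundary of $\widetilde\cY$ supports the exceptional locus and the ideal $\fa$, which has become principal. Locally the map to $S$ is monomial, $t_i=\prod_jz_j^{e_{ij}}$, where each coordinate either defines a boundary component or does not vanish.

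Let $D$ be the boundary of $S$. In such a chart, $|\fa|^{-2\eps}\mu_t$ is comparable to
\begin{equation}\label{eq:haar}
\prod_{j\ \mathrm{boundary}}|z_j|^{2\kappa_j}\ \Big|\bigwedge\frac{dz_j}{z_j}\Big/\bigwedge\frac{dt_i}{t_i}\Big|^2,
\end{equation}
where $\kappa_j$ is the log discrepancy of $\{z_j=0\}$ for $(\cY,\pi^*D,\fa^\eps)$. Inversion of adjunction \cite{Ka}, applied successively to coordinates on $S$, shows that $(\cY,\pi^*D,\fa^{2\eps})$ is log canonical. In particular $\kappa_j\geq0$.

Let $v$ be a monomial valuation, with rational weights, in the $z_j$ such that $\kappa_j=0$. Its log discrepancy is zero, and stays nonnegative when $\eps$ is doubled. Hence $v(\fa)=0$, and the center of $v$ meets the locus where $\pi$ is smooth. There $\pi^*D$ has normal crossings, so $v$ is monomial in the $t_i$. Thus the numbers $v(t_i)$ determine $v$ up to finitely many choices. It follows that the columns of $(e_{ij})$ with $\kappa_j=0$ are linearly independent.

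Complete them to a basis of the column space. The remaining $n$ coordinates map each fiber to $(\CC^*)^n$ with bounded degree, and the form in \eqref{eq:haar} is a constant multiple of the product of their logarithmic differentials. Each of these coordinates is nonvanishing or has $\kappa_j>0$. So the integral is bounded.
\end{proof}

\begin{prop}\label{prop:tame}
Let $t_j\to t$ with $Y_{t_j}$ smooth. Let $\omega_j$ be closed forms in K\"ahler classes on $Y_{t_j}$, with
$$C^{-1}\varpi^*\eta_\cX\leq\omega_j\leq C\eta_\cY.$$
Then $(Y_{t_j},\omega_j,\mu_{t_j},\varpi^*\eta_\cX)$ satisfies {\rm(T1)--(T3)} with a fixed $A$. If moreover $\omega_j$ converges in $C^\infty_{loc}(X_t^\circ)$ to a K\"ahler form of $X_t$, the sequence converges tamely to $X_t$.
\end{prop}

\begin{proof}
Conditions (T1) and (T3) are immediate. Put $\Sigma=Y_t\setminus X_t^\circ$. Generic linear projections in local embeddings give finitely many finite maps $(p,\pi):U\to\mathbb B\times S$, where $\mathbb B\subset\CC^n$ is a ball. We choose them, and smaller closed balls $\mathbb B'$, so that on the fibers near $Y_t$
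$$\eta_\cY^n\leq C\sum 1_{p^{-1}(\mathbb B')}\,p^*dV.$$
Each $p(\Sigma)$ is a proper analytic subset. So small neighborhoods of $\Sigma$ have uniformly small mass for $\eta_\cY^n$, and by Lemma~\ref{lem:Lp} for $\mu_{t_j}$. This gives the convergence of the volumes and of the normalizing factors.

It remains to prove (T2). Let $\varphi_j$ be $\omega_j$-psh with $\sup\varphi_j=0$. On $U\cap Y_{t_j}$, the function $u_j=\varphi_j+C|z|^2-C'$ is psh and negative. Through every point of $\mathbb B'$ passes a disc in $\mathbb B$ whose boundary avoids $p(\Sigma)$. The maximum principle on the preimages of these discs gives a fixed compact set $K\subset X_t^\circ$ with $\sup_K\varphi_j\geq-C$. Since $X_t^\circ$ is connected, $\varphi_j$ is bounded in $L^1_{loc}(X_t^\circ)$.

The sums $p_*u_j$ over the fibers of $p$ therefore form a relatively compact family of psh functions on $\mathbb B$. By Skoda's theorem, $\int_{\mathbb B'}e^{-\alpha p_*u_j}dV\leq C$ for some $\alpha>0$. As $u_j\geq p^*p_*u_j$, we get $\int e^{-\alpha\varphi_j}\eta_\cY^n\leq C$. The sequence $\varphi_j$ was arbitrary, so H\"older's inequality and Lemma~\ref{lem:Lp} give (T2).
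\end{proof}

\section{Representing K\"ahler classes on surfaces}\label{sec:rep}

In this section $X$, $\Omega_0$ and $\cX\to S$ are as in Theorem~\ref{th:A}, with $G(X)$ arbitrary.

\subsection{Simultaneous partial resolution}\label{sec:res}
Near a singular point, $\cX$ is induced from the semi-universal $\QQ$-Gorenstein deformation \cite{KSB}. After a Galois cover of its base by a Weyl group, that deformation has a simultaneous crepant partial resolution. For a rational double point it is Brieskorn's resolution \cite{Sl}. For $\frac1{dm^2}(1,dma-1)$ the family is
$$\Big\{uv=\prod_{i=1}^d(w^m-c_i)\Big\}\Big/\ZZ_m,$$
and the group permutes the $c_i$. One takes the graph of the functions $u/\prod_{i\leq l}(w^m-c_i)$, $0<l<d$, which has charts $\{u_iv_i=w^m-c_i\}/\ZZ_m$ \cite{BC}. We use the following standard properties of these models.
\begin{enumerate}
\item A fiber with only rational double points is replaced by its minimal resolution.
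\item The remaining singularities have rational homology balls as Milnor fibers. So all fibers have the same real homology, and $H_2$ has as a basis the exceptional curves $C_l$ of the central fiber.
\item The $C_l$ correspond to the simple reflections $s_l$. Over the wall of $s_l$, a multiple of $C_l$ is effective. Off this wall, the fibers over $c$ and $s_lc$ are the same partial resolution, and their identification acts on $H^2$ by the reflection in $C_l$.
\item There are smooth closed forms $\beta_l\geq0$, with local potentials, such that $\int_{C_{l'}}\beta_l=\delta_{ll'}$. They are pulled back from the flag manifold in the first case, and from $\PP^1$ by the above functions in the second.
\end{enumerate}

After a finite base change we get an admissible family $\cY\to\cX\to S$, with $Y_t=\widehat X_t$ whenever the latter is defined, and $H^2(Y_t,\RR)=H^2(Y_0,\RR)$.

Let $\Omega$ be a K\"ahler class on $Y_t$. If $\Omega\cdot C_l<0$, then $t$ is off the wall of $s_l$, and changing the lift $t$ replaces $\Omega$ by its reflection. After finitely many steps,
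\begin{equation}\label{eq:chamber}
\Omega\cdot C_l\geq0\quad\text{for all }l.
\end{equation}
The distance to $\Omega_0$ has not changed, so we always assume \eqref{eq:chamber}.

\subsection{Background forms}
Taking a regularized maximum of potentials near the singular points, we find a K\"ahler form $\omega\in\Omega_0$ on the complex space $X$. It differs from the orbifold metric by a bounded potential.

\begin{prop}\label{prop:forms}
Let $\Omega_j$ be K\"ahler classes on $\widehat X_{t_j}$, with $(t_j,\Omega_j)\to(0,\Omega_0)$. There are forms $\omega_j\in\Omega_j$ for which $\widehat X_{t_j}$ converges tamely to $(X,\omega,\mu_0)$.
\end{prop}

\begin{proof}
Take $S$ Stein and so small that $\cY$ retracts onto $Y_0$. The maps $H^i(Y_0,\CC)\to H^i(Y_0,\cO)$ are onto, by Hodge theory on the orbifold $X$ and rationality of the singularities. Hence the sheaves $R^i\pi_*\cO$ are free near $0$ and commute with base change.

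On a fine Stein cover of $\cY$, choose holomorphic \v Cech cocycles $e_k$ giving a basis of $R^2\pi_*\cO$, and real cocycles $c(\Omega)$ representing the classes $\Omega\in H^2(\cY,\RR)$. We can write
$$c(\Omega)=\sum q_k(\Omega)e_k+\delta h(\Omega),\qquad q_k(\Omega)\in\cO(S),$$
where $c$, $q_k$ and the holomorphic cochain $h$ are linear in $\Omega$.

If $\Omega$ has type $(1,1)$ on $Y_t$, then $q_k(\Omega)(t)=0$. So $\operatorname{Im}h(\Omega)$ is a cocycle of pluriharmonic functions on $Y_t$. Given a partition of unity $(\zeta_\beta)$, the forms $dd^c\sum_\beta\zeta_\beta\operatorname{Im}h_{\alpha\beta}(\Omega)$ patch together on $Y_t$. Up to a universal factor they give a representative $\gamma_t(\Omega)$ of $\Omega$. Its local potentials are restrictions of smooth functions on $\cY$ which are linear in $\Omega$.

Let $\cU$ be the preimage of a small Stein neighborhood in $\cX$ of the singular points of $X$. Then $H^1(\cU,\cO)=H^2(\cU,\cO)=0$. So $e_k=\delta e_k'$ on $\cU$. Replacing $h$ by $h+\sum q_ke_k'$, we see that on $\cU$ the form $\gamma_t(\Omega)$ is the restriction of a form with local potentials, which is linear in $\Omega$ and represents $\Omega|_\cU$. Since $H^1(\cU,\cO)=0$, this form equals
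$$\sum(\Omega\cdot C_l)\beta_l+dd^cw(\Omega),$$
with $w(\Omega)$ smooth and linear in $\Omega$. Subtracting $dd^c$ of a cut-off of $w(\Omega)$, we arrange that $\gamma_t(\Omega)=\sum(\Omega\cdot C_l)\beta_l$ on a fixed neighborhood of the curves $C_l$.

Now $\gamma_0(\Omega_0)$ is a form on $X$ vanishing near the singular points. So $\omega=\gamma_0(\Omega_0)+dd^cv$, where $v$ is smooth, and strictly psh near these points. Extend $v$ to $\cX$ with the same properties, and put
$$\omega_j=\gamma_{t_j}(\Omega_j)+dd^cv.$$
We have $\omega_j\leq C\eta_\cY$. Near the curves $C_l$, \eqref{eq:chamber} gives $\omega_j\geq dd^cv\geq C^{-1}\varpi^*\eta_\cX$. Away from them, $\omega_j\to\omega$ smoothly. Proposition~\ref{prop:tame} applies.
\end{proof}

\section{Estimates for the K-energy}\label{sec:est}

\subsection{Functionals}
Put $\omega_\varphi=\omega+dd^c\varphi$ and $\MA(\varphi)=V^{-1}\omega_\varphi^n$. For a closed form $\theta$ put $\bar\theta=nV^{-1}\int\theta\wedge\omega^{n-1}$. For potentials of finite energy define
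\begin{align*}
\bE(\varphi)&=\frac1{(n+1)V}\sum_{k=0}^n\int\varphi\,\omega_\varphi^k\wedge\omega^{n-k},\\
\bJ^\theta(\varphi)&=\frac1V\sum_{k=0}^{n-1}\int\varphi\,\theta\wedge\omega_\varphi^k\wedge\omega^{n-1-k}-\bar\theta\,\bE(\varphi),\\
\bI(\varphi,\psi)&=\int(\varphi-\psi)(\MA(\psi)-\MA(\varphi)).
\end{align*}
The entropy is $\bH(\varphi)=\Ent(\MA(\varphi)|\mu)$, where $\Ent(\nu|\mu)=\int\log(\nu/\mu)\,\nu$. The K-energy is $\bM=\bH-\bJ^\rho$. As a function of $\omega_\varphi$, it depends on $\omega$ and $\mu$ only through an additive constant. We also use Aubin's functional
\begin{equation}\label{eq:D}
\bD_\psi(\varphi)=\bJ^\omega(\varphi)+\int\psi\MA(\varphi)-\bE(\psi),
\end{equation}
which lies between $\frac1{n+1}\bI(\varphi,\psi)$ and $\bI(\varphi,\psi)$.

We rely on the following known results.
\begin{itemize}
\item[(K1)] \cite{BBEGZ} On a klt space, a probability measure of finite entropy equals $\MA(\varphi)$ for a unique $\varphi$ of finite energy with $\int\varphi\mu=0$. If the density is bounded, so is $\varphi$. The sets $\{\bH\leq R\}$ are compact for the strong topology, in which $\bI$, $\bE$, $\bJ^\theta$ and $\MA$ are continuous. The functional $\bI$ satisfies the triangle inequality up to a factor depending on $n$.
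\item[(K2)] \cite[Theorem A]{DGG} Under (T2), if $\MA(\varphi)=f\mu$ and $p>1$, then $\osc\varphi$ is bounded in terms of $n$, $A$, $p$ and $\|f\|_{L^p(\mu)}$.
\item[(K3)] Two bounded potentials on a klt space are joined by a bounded geodesic, the largest subgeodesic between them. It is Lipschitz in time. Along it $\bE$ is affine and $\bM$ is convex (\cite{BB}, \cite[Proposition 4.7]{PTT}).
\item[(K4)] \cite{Ch,Ha,BB,CC} Let $\omega_\psi$ be a K\"ahler form on a manifold. There is a maximal interval $(\delta^*,\infty)$, with $0\leq\delta^*<\infty$, on which $\bM+\delta\bD_\psi$ has a smooth critical point $\varphi_\delta$. It is a global minimizer and depends smoothly on $\delta$. If $\bH(\varphi_\delta)$ is bounded along a sequence $\delta\to\delta^*$, then $\delta^*=0$ and a subsequence converges smoothly to a CSCK metric.
\end{itemize}
We call $(\varphi_\delta)$ the \emph{continuity path} of $\psi$.

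Assume (T1) and (T2), which also hold on a fixed klt space. Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\int|u|\MA(\varphi)\leq A(\bH(\varphi)+\log A)\qquad(u\ \omega\text{-psh},\ \sup u=0).
\end{equation}
If $\sup\varphi=0$, then $|\bJ^\rho(\varphi)|\leq C\int|\varphi|\MA(\varphi)\leq C(1+\bI(\varphi,0))$. Hence \emph{a bound on $\bH$ gives bounds on $\bI(\cdot,0)$ and $|\bM|$, and upper bounds on $\bI(\cdot,0)$ and $\bM$ give a bound on $\bH$}.

Next suppose that $\bI(\varphi,0)$ and $\bI(\psi,0)$ are bounded, that $\pm\theta\leq A\omega$, and put $u=\varphi-\psi$. By \cite[Lemma 1.9]{BBEGZ}, for any product $T$ of $n-1$ factors among $\omega,\omega_\varphi,\omega_\psi$,
\begin{equation}\label{eq:grad}
V^{-1}\int du\wedge d^cu\wedge T\leq C\,\bI(\varphi,\psi)^{2^{1-n}}.
\end{equation}
After integration by parts and Cauchy--Schwarz, this controls the difference between $\bJ^\theta(\varphi)-\bJ^\theta(\psi)$ and $V^{-1}\int u\,(n\theta\wedge\omega^{n-1}-\bar\theta\omega^n)$. Thus
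\begin{equation}\label{eq:holder}
|\bJ^\theta(\varphi)-\bJ^\theta(\psi)|\leq C\,\bI(\varphi,\psi)^{2^{-n}}+C\|\varphi-\psi\|_{L^1(\mu)}.
\end{equation}

\subsection{A priori estimates}
We need the estimates of Chen and Cheng \cite{CC} with constants depending only on $A$. The envelope argument below is of the kind used in \cite{DGL}. The use of the Chern--Lu formula in degenerating families follows \cite{PTT}.

\begin{lemma}\label{lem:env}
Assume {\rm(T2)}. Let $\varphi$ be a smooth K\"ahler potential with $\sup\varphi=0$, $\MA(\varphi)=e^F\mu$ and $\bH(\varphi)\leq R$. By Yau's theorem, solve
$$\MA(\psi)=\beta^{-1}\sqrt{1+F^2}\,e^F\mu,\qquad\sup\psi=0,$$
where $1\leq\beta\leq R+2$. Then $\varphi\geq a\psi-C(a,R,A,n)$ for $0<a\leq\frac12$. In particular $\int e^{-\lambda\varphi}\mu\leq C(\lambda,R,A,n)$ for all $\lambda>0$.
\end{lemma}

\begin{proof}
Let $u$ be the largest $\omega$-psh function below $h=(\varphi-a\psi)/(1-a)$. On the contact set $K=\{u=h\}$ we have $\omega_h\geq0$, and $\MA(u)=1_K\MA(h)$ \cite{Be19}. So $\omega_\varphi\geq a\omega_\psi$ on $K$, which gives $|F|\leq\beta a^{-n}$ there. Hence
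$$\MA(u)\leq2^n1_Ke^F\mu\leq C1_K\mu.$$
By (K2), $\osc u\leq C$. Also $\mu(K)\geq1/C$, so by (T2) there is a point of $K$ where $\varphi\geq-C$. At this point $u\geq-2C$. Therefore $h\geq u\geq-C$ everywhere.
\end{proof}

\begin{prop}\label{prop:apriori}
Assume {\rm(T2)}, {\rm(T3)} and $\Ric\mu\geq-A\omega$. Let $\varphi$ be a smooth solution of
$$\MA(\varphi)=e^F\mu,\qquad\Delta_\varphi F=\tr_\varphi\theta-\bar\theta,$$
where $\pm\theta\leq A\omega$ and $\bH(\varphi)\leq R$. Then $\osc\varphi+\sup|F|\leq C(R,A,n)$.

On a coordinate ball where $\eta$ is uniformly positive and $\omega$, $\theta$, $\log(V\mu)$ are bounded in $C^\infty$, all derivatives of $\varphi$ satisfy uniform interior bounds.
\end{prop}

\begin{proof}
Traces, norms and $\Delta$ refer to $\omega_\varphi$. Put $\tau=\tr\omega$ and take $\sup\varphi=0$.

\emph{Step 1: uniform bounds.} Let $\psi$ be as in Lemma~\ref{lem:env} and $\eps=1/(2A)$. Then
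$$\Delta\big(F+\eps\psi-(A+1)\varphi\big)\geq\eps\tr\omega_\psi-C\geq\eps n(|F|/\beta)^{1/n}-C.$$
So $F\leq C$ at the maximum of $F+\eps\psi-(A+1)\varphi$. By Lemma~\ref{lem:env}, $\eps\psi-(A+1)\varphi\leq C$. Hence $F\leq C-\eps\psi$ everywhere, and $e^F$ is bounded in $L^2(\mu)$. By (K2), $\varphi$ and $\psi$ are bounded, so $F\leq C$.

Let $\MA(\psi')=\mu$, so that $\psi'$ is bounded. At the minimum of $F+(A+1)\varphi-\psi'$ we find $ne^{-F/n}\leq\tr\omega_{\psi'}\leq C$. Hence $F\geq-C$. Integrating $F\Delta F$ also gives $\int|\partial F|^2\MA(\varphi)\leq C$.

\emph{Step 2: integral bounds.} Locally $\eta$ is pulled back by a holomorphic map $\iota$. Put
$$w=1+\tr\eta,\qquad P=\eta/w,\qquad T=\nabla\partial\iota-\partial\log w\otimes\partial\iota.$$
Expanding the square gives $|T|^2\leq|\nabla\partial\iota|^2-|\partial w|^2/w$. Since $\nabla_jP_{i\bar k}=w^{-1}\langle T_{ji},\partial_k\iota\rangle$, we have $|\dv P|^2\leq|T|^2/w$. As $\Ric\omega_\varphi\geq-A\omega-dd^cF$, the Chern--Lu formula yields
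$$\Delta\log w\geq|\dv P|^2-\langle dd^cF,P\rangle-C\tau.$$
For $p\geq1$ let $U=p\log w+\frac12p^2F^2-N\varphi$. We integrate against $\MA(\varphi)$. Since $0\leq P\leq\omega_\varphi$, integration by parts gives
\begin{align*}
p\Big|\int e^U\langle dd^cF,P\rangle\Big|&\leq p\int e^U|\partial F|\,(|\partial U|+|\dv P|)\\
&\leq\int e^U\big(|\partial U|^2+p|\dv P|^2+p^2|\partial F|^2\big).
\end{align*}
Therefore
$$0=\int e^U(\Delta U+|\partial U|^2)\geq\int e^U\big((N-C_p)\tau-nN-C_p\big).$$
Take $N=C_p+1$. Since $w\leq1+A\tau$, we get $\int w^{p+1}\leq C_p'\int w^p$. By H\"older's inequality, $w$ is bounded in every $L^p$.

\emph{Step 3: local bounds.} On the ball let $g$ be the matrix of $\omega_\varphi$, let $e$ be the flat metric, and put $\ell=\log\det g$. Then $\ell$ is bounded, and $\Lambda=1+\tr_eg+\tr_ge$ is bounded in every $L^p$. We have $\Delta\ell=h:=\tr\theta'-\bar\theta$, with $\theta'$ bounded in $C^\infty$. Put $Q=\sum_k|\partial_kg|^2$. Since $\Ric g=-dd^c\ell$, Bochner's formula gives
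\begin{align*}
e^{-\ell/2}\Delta(e^{\ell/2}|\partial\ell|^2)&=|\ell_{ij}+\tfrac12\ell_i\ell_j|^2+|\ell_{i\bar j}|^2+2\operatorname{Re}\langle\partial h,\partial\ell\rangle+\tfrac12h|\partial\ell|^2,\\
\Delta\tr_eg&=\Delta_e\ell+Q.
\end{align*}
Here $|h|\leq C\Lambda$, $|\partial h|\leq C\Lambda^2(1+Q^{1/2})$ and $|\Delta_e\ell|\leq\Lambda|\ell_{i\bar j}|$. Hence $u=e^{\ell/2}|\partial\ell|^2+\tr_eg$ satisfies $\Delta u\geq-C\Lambda^4u$. By Steps 1 and 2, $u$ is bounded in $L^1$.

Test this inequality against $\zeta^2u^{q-1}$, for a cut-off $\zeta$ and $q\geq2$. Since $\Lambda$ lies in every $L^p$, the H\"older and Sobolev inequalities give
$$\|\zeta u^{q/2}\|_{L^r}\leq Cq\,\|(\zeta+|d\zeta|_e)u^{q/2}\|_{L^{r'}}$$
for some fixed $r>r'>2$. Moser iteration and interpolation bound $u$ in the interior. So $g$ is uniformly equivalent to $e$, and $\ell$ is Lipschitz. The $C^{2,\alpha}$ estimate for H\"older right hand sides \cite{Wa} and Schauder theory finish the proof.
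\end{proof}

\subsection{Passing to the limit}
Let $Y_j$ converge tamely to $X$, and normalize potentials by $\int\varphi\mu=0$. We say that smooth K\"ahler potentials $\varphi_j$ on $Y_j$ \emph{converge} to $\varphi$ if their entropies are bounded and $\MA(\varphi_j)\to\MA(\varphi)$ weakly on $X^\circ$.

A \emph{model potential} on $X$ is a solution of $\MA(\psi)=f\mu$, where $f$ is smooth, positive, and constant outside a compact subset of $X^\circ$. By truncation, mollification and (K1), every $\varphi$ of finite entropy is a strong limit of model potentials $\psi^k$, whose densities converge in $L^1$ and whose entropies converge to $\bH(\varphi)$.

Given a model potential $\psi$, transport $f$ to $Y_j$ and normalize it. Yau's theorem gives potentials $\psi_j$. Apply Proposition~\ref{prop:apriori} to the measure $\MA(\psi_j)$, with $F=0$ and $\theta=0$. It shows that the $\psi_j$ are uniformly bounded and, by uniqueness, converge to $\psi$ in $C^\infty_{loc}(X^\circ)$. The measures $\omega_j^k\wedge\omega_{\psi_j}^{n-k}$ have mass $V_j\to V$, so no mass is lost at the singularities. Hence $\bE(\psi_j)$, $\bJ^{\omega_j}(\psi_j)$ and $\bJ^{\rho_j}(\psi_j)$ converge to their values at $\psi$.

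The next statement adapts the compactness theorem of \cite{PTT}.

\begin{prop}\label{prop:gamma}
\leavevmode
\begin{enumerate}
\item A sequence of bounded entropy has a convergent subsequence.
\item If $\varphi_j\to\varphi$, then $\bH(\varphi)\leq\liminf\bH(\varphi_j)$ and $\bJ^{\rho_j}(\varphi_j)\to\bJ^\rho(\varphi)$. Also $\bD_{\psi_j}(\varphi_j)\to\bD_\psi(\varphi)$ for every model potential $\psi$.
\item Every $\varphi$ of finite entropy is the limit of a sequence with $\bH(\varphi_j)\to\bH(\varphi)$.
\end{enumerate}
\end{prop}

\begin{proof}
Densities of bounded entropy are uniformly integrable. So along a subsequence they converge weakly in $L^1$ to a probability density $f$, and the entropy is lower semicontinuous. By (K1), $f\mu=\MA(\varphi)$. This gives (1) and the first claim of (2).

Along a further subsequence, $\varphi_j\to u$ almost everywhere. By Lemma~\ref{lem:env}, $\int e^{\lambda|\varphi_j|}\mu_j\leq C_\lambda$ for all $\lambda$. Because of Young's inequality $xy\leq\lambda^{-1}(y\log y+e^{\lambda x})$, the product of such a function with a density of bounded entropy is uniformly integrable.

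Take model potentials $\psi^k\to\varphi$ as above, with densities $f^k$. By Egorov's theorem,
$$\lim_j\bI(\varphi_j,\psi_j^k)=\int(u-\psi^k)(f^k-f)\mu.$$
By the same uniform integrability, the right side tends to $0$ as $k\to\infty$. Now \eqref{eq:grad} shows that $u=\varphi$. Then \eqref{eq:holder} reduces the convergence of $\bJ^{\rho_j}$ and $\bJ^{\omega_j}$ to the case of model potentials. With \eqref{eq:D}, this proves (2). For (3), take a diagonal sequence among the $\psi^k_j$.
\end{proof}

\begin{lemma}\label{lem:path}
Suppose $\bM$ is bounded below on $X$. Let $\psi$ be a model potential, $\varphi_{j,s}$ the continuity path of $\psi_j$, and $\delta>0$. For large $j$, $\varphi_{j,\delta}$ exists and has entropy bounded independently of $j$. The limit of any convergent subsequence minimizes $\bM+\delta\bD_\psi$, and the entropies converge to its entropy.
\end{lemma}

\begin{proof}
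Choose $R$ with $\delta R>\bM(\psi)-\inf\bM$. By minimality,
$$\bM(\varphi_{j,s})+s\,\bD_{\psi_j}(\varphi_{j,s})\leq\bM(\psi_j).$$
Since $\bM\geq-C(1+\bD_{\psi_j})$, we have $\bD_{\psi_j}(\varphi_{j,s})\to0$ as $s\to\infty$.

Suppose this quantity equals $R$ for some $s\geq\delta$, for infinitely many $j$. Those potentials have bounded entropy, and a limit of them satisfies $\bM\leq\bM(\psi)-\delta R$, which is impossible. So for large $j$ the quantity stays below $R$ as long as $s\geq\delta$. The entropy then stays bounded, and $\delta_j^*<\delta$ by (K4).

The last assertions follow by comparing $\varphi_{j,\delta}$ with the sequences of Proposition~\ref{prop:gamma}(3).
\end{proof}

In the next lemma nothing is assumed about the $u_j$. This will allow us to move the continuity path by unbounded group elements.

\begin{lemma}\label{lem:almost}
Let $u_j$ be arbitrary K\"ahler potentials on $Y_j$, and let $\delta_j\geq0$ tend to $0$. Suppose that $\varphi_j$ minimizes $\bM+\delta_j\bD_{u_j}$ and that $\varphi_j\to\varphi$. Then $\varphi$ minimizes $\bM$, and $\bH(\varphi_j)\to\bH(\varphi)$.
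\end{lemma}

\begin{proof}
Take $\sup u_j=0$. By \eqref{eq:D} and \eqref{eq:jensen}, $\bD_{u_j}+\bE(u_j)$ is uniformly bounded on potentials of bounded entropy. So $\bM(\varphi_j)\leq\bM(\varphi_j')+O(\delta_j)$ for every convergent sequence $\varphi_j'$. Apply Proposition~\ref{prop:gamma}.
\end{proof}

\section{Singular CSCK metrics}\label{sec:sing}

\subsection{Minimizing property}

\begin{lemma}\label{lem:orb}
Let $X$ be klt, and let $\omega_\varphi$ be a smooth CSCK metric on $X^\circ$, of scalar curvature $\bar\rho$. Suppose that $\varphi$, $F=\log(\MA(\varphi)/\mu)$ and the Ricci curvature are bounded. Then $\varphi$ minimizes $\bM$. This applies to orbifold CSCK metrics and to singular K\"ahler--Einstein metrics.
\end{lemma}

\begin{proof}
It suffices to compare $\varphi$ with a model potential. Let $\varphi_s$ be the geodesic joining them, and $u=\varphi_s-\varphi$. By Jensen's inequality $\bH(\varphi_s)\geq\int F\MA(\varphi_s)$, with equality at $s=0$. The function $F$ is a difference of bounded quasi-psh functions, so we can integrate by parts:
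\begin{multline*}
\bM(\varphi_s)-\bM(\varphi)\geq\frac1V\int u\,\Big(\frac{\bar\rho}{n+1}\sum_{k=0}^n\omega_{\varphi_s}^k\wedge\omega_\varphi^{n-k}\\
-\Ric\omega_\varphi\wedge\sum_{k=0}^{n-1}\omega_{\varphi_s}^k\wedge\omega_\varphi^{n-1-k}\Big).
\end{multline*}
The part linear in $u$ vanishes by the CSCK equation. Since $\pm\Ric\omega_\varphi\leq C\omega_\varphi$, the rest is at least $-C\,\bI(\varphi_s,\varphi)$.

As $s\to0$, $u/s$ converges pointwise and boundedly. The densities of $\MA(\varphi_s)$ have bounded entropy by (K3), so they converge weakly in $L^1(\mu)$ to $e^F$. Hence $\bI(\varphi_s,\varphi)=o(s)$. The convex function $\bM(\varphi_s)$ is therefore nondecreasing.
\end{proof}

\subsection{Regularity and uniqueness}
For the rest of this section, $X$ is a tame limit. We select a given minimizer by a small twist, as in \cite{BDL,CC}.

\begin{prop}\label{prop:reg}
Every minimizer $\varphi$ of $\bM$ defines a smooth CSCK metric on $X^\circ$. For the minimizers with $\bH\leq R$, the functions $\varphi$ and $F=\log(\MA(\varphi)/\mu)$ are uniformly bounded on $X$, and bounded in $C^\infty_{loc}(X^\circ)$.
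\end{prop}

\begin{proof}
Take model potentials $\psi^k\to\varphi$. Choose $\delta_k\to0$ so fast that $\delta_k\psi^k\to0$ in $C^\infty_{loc}$ and $\delta_k\limsup_j\|\psi^k_j\|_\infty\to0$. Lemma~\ref{lem:path} gives minimizers $\varphi^k$ of $\bM+\delta_k\bD_{\psi^k}$, which are limits of smooth solutions on $Y_j$.

Since $\varphi$ minimizes $\bM$, we have $\bD_{\psi^k}(\varphi^k)\leq\bD_{\psi^k}(\varphi)\to0$ and $\bM(\varphi^k)\to\bM(\varphi)$. So $\varphi^k\to\varphi$ strongly, and $\bH(\varphi^k)\to\bH(\varphi)$.

The smooth solutions satisfy the system of Proposition~\ref{prop:apriori} with $\theta=\rho_j-\delta_k\omega_j$, for the probability measure $\mu'$ proportional to $e^{-\delta_k\psi^k_j}\mu_j$. We have $\Ric\mu'\geq\rho_j-\delta_k\omega_j$. So for large $k$ and $j\geq j(k)$, the estimates hold with constants depending only on $R$ and the tame sequence. Let $j\to\infty$, then $k\to\infty$.
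\end{proof}

\begin{prop}\label{prop:uniq}
Let $\varphi_0,\varphi_1$ be minimizers of $\bM$. There is $\xi\in\operatorname{Lie}G(X)$ such that $\omega_{\varphi_1}=\exp(\xi)^*\omega_{\varphi_0}$ and $J\xi$ preserves $\omega_{\varphi_0}$.
\end{prop}

\begin{proof}
\emph{Step 1: the geodesic is smooth on $X^\circ$.} By (K3), the geodesic $\varphi_s$ consists of minimizers, of bounded entropy. So Proposition~\ref{prop:reg} applies uniformly in $s$. Write $\omega_s=\omega_{\varphi_s}$.

Integrating the linearized scalar curvature along a segment, we see that $\varphi_s-\varphi_{s'}$ solves a linear elliptic equation of order four. Its coefficients are bounded in $C^\infty_{loc}$. Hence $s\mapsto\varphi_s$ is Lipschitz in every $C^k_{loc}$. The geodesic equation then reads $\ddot\varphi=|\partial\dot\varphi|^2$ in the sense of distributions, as one sees by mollifying in $s$. By induction, $\varphi$ is smooth on $X^\circ\times(0,1)$.

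\emph{Step 2: its velocity has holomorphic gradient.} View $s$ as the real part of the coordinate on a cylinder $\mathbb A$, and put $\Theta=\omega+dd^c\varphi$ on $X\times\mathbb A$. Then $\Theta\geq0$ and $\Theta^{n+1}=0$. Let $v_s=\nabla^{1,0}\dot\varphi_s$. On $X^\circ\times\mathbb A$ we have the classical pointwise identity for smooth geodesics
\begin{equation}\label{eq:BB}
(dd^cF-\rho)\wedge\Theta^n=c\,|\bar\partial v_s|^2\,\omega_s^n\wedge dV_{\mathbb A},\qquad c>0.
\end{equation}
Let $\kappa(s)\geq0$ be a test function. The function $\bE$ is affine, and $dd^c\bJ^\rho$ is the fiber integral of $V^{-1}\rho\wedge\Theta^n$. Since $\bM$ is constant, we get
\begin{equation}\label{eq:const}
\int_{X\times\mathbb A}(F\,dd^c\kappa-\kappa\rho)\wedge\Theta^n=0.
\end{equation}

We must integrate by parts across the singular set. Take an $\omega$-psh function $\sigma\leq0$, smooth on $X^\circ$ and tending to $-\infty$ along the singular set. Put $\zeta_k=\zeta(\sigma/k)$, where $\zeta=1$ on $[-1,0]$ and $\zeta=0$ on $(-\infty,-2]$. The bounded functions $\sigma_k=k(e^{\sigma/k}-1)$ satisfy $\sigma\leq\sigma_k\leq0$ and
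$$\omega_{\sigma_k}\geq e^{\sigma/k}(\omega_\sigma+k^{-1}d\sigma\wedge d^c\sigma).$$
Therefore
\begin{equation}\label{eq:cut}
\pm dd^c\zeta_k+d\zeta_k\wedge d^c\zeta_k\leq Ck^{-1}(\omega+\omega_{\sigma_k}).
\end{equation}
Over a compact part of $\mathbb A$, the mass of $\omega_{\sigma_k}\wedge\Theta^n$ is at most $C+C\int|\sigma|\mu$, by Stokes' formula and the bound on $F$. Using again that $F$ is bounded, and Cauchy--Schwarz for the cross term, we obtain
$$\int\zeta_k\kappa\,dd^cF\wedge\Theta^n=\int F\,dd^c(\zeta_k\kappa)\wedge\Theta^n\longrightarrow\int F\,dd^c\kappa\wedge\Theta^n.$$
With \eqref{eq:BB} and \eqref{eq:const}, this gives $\bar\partial v_s=0$.

\emph{Step 3: the vector field.} Differentiate $v_s\lrcorner\,\omega_s=i\bar\partial\dot\varphi_s$ in $s$ and use $\ddot\varphi=v_s(\dot\varphi)$. We find that $v=v_s$ does not depend on $s$. It extends to the normal space $X$. The field $\xi=\operatorname{Re}v$ satisfies $L_\xi\omega_s=\dot\omega_s$ and $L_{J\xi}\omega_s=0$. So $\omega_s=\exp(s\xi)^*\omega_0$.

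Finally let $\beta$ be a holomorphic $1$-form on an equivariant resolution. The function $\beta(v)$ is constant, and
$$\beta(v)\,\omega_s^n=n\,\beta\wedge i\bar\partial\dot\varphi_s\wedge\omega_s^{n-1}.$$
Multiply by $\zeta_k$ and integrate by parts. Since $\dot\varphi_s$ is bounded, \eqref{eq:cut} and Cauchy--Schwarz give $\beta(v)=0$. Thus $\xi\in\operatorname{Lie}G(X)$.
\end{proof}

\subsection{Automorphisms and degenerations}
As in \cite{LWZ}, we handle real classes by embedding in a product $\PP=\prod\PP^{N_i}$. Let $\Gamma=\prod\mathrm{SL}_{N_i+1}(\CC)$, and $\omega=\omega_a=\sum a_i\omega_{FS,i}$ with $a_i\geq0$. For $g\in\Gamma$ we have $g^*\omega=\omega+dd^c\psi_g$, where
$$\psi_g=\sum a_i\log\frac{|g_ix_i|^2}{|x_i|^2}.$$

\begin{lemma}\label{lem:deligne}
Let a connected reductive group $G$, mapping to $\Gamma$, act on a reduced affine scheme $B$ with a fixed point $0$. Let $\cY\subset\PP\times B$ be an invariant admissible family. Shrink $B$ to a suitable invariant affine neighborhood of $0$. Then for every $a$ with $V>0$ there are homomorphisms $\chi_a,\chi_a':G\to\RR$ such that on $Y_b$
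$$\bM(\psi_g)=\chi_a(g)+O(1),\qquad\bE(\psi_g)=\chi_a'(g)+O(1),$$
as long as $b$ and $gb$ stay in a compact set. They are real combinations of logarithms of moduli of characters.

If a one parameter subgroup $\lambda$ is such that $\lambda(\tau)b$ converges as $\tau\to0$, then $\chi_a(\lambda(e^{-1}))$ is a positive multiple of the invariant $\DF$ of the induced test configuration.
\end{lemma}

\begin{proof}
Consider the finitely many Deligne pairings of the hyperplane bundles $L_i$ and of $mK_{\cY/B}$. They are $G$-line bundles on $B$, and their natural metrics are continuous \cite{Mo}. By reductivity each has a semi-invariant section which is nonzero at $0$. Shrink $B$ so that these sections vanish nowhere. Then $g$ changes the logarithm of each metric by the logarithm of the modulus of a character, up to $O(1)$.

Put $L=\sum a_iL_i$. By the change of metric formula, $(n+1)V\bE(\psi_g)$ is this change for $\langle L^{n+1}\rangle$. Moreover
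$$\bH(\psi_g)=\Ent(V^{-1}\omega^n|\mu_{gb})+\int\log\frac{g^*\mu_{gb}}{\mu_b}\,\MA(\psi_g),$$
and the first term is bounded. So, up to $O(1)$, $V\bM(\psi_g)$ is the change for $\langle K,L^n\rangle+\frac{\bar\rho}{n+1}\langle L^{n+1}\rangle$. The weight of $\lambda$ on this bundle is the intersection number defining $\DF$; compare \cite{BHJ}.
\end{proof}

We say that a subvariety of $\PP$ \emph{spans} if none of its projections lies in a hyperplane.

\begin{lemma}\label{lem:proper}
Let all $a_i>0$. Suppose that $X_k\to X'$ in the Hilbert scheme and that $h_kX_k=X$, with $h_k\in\Gamma$. Suppose that $X$ and $X'$ are reduced, irreducible and span. If
$$\int_{X_k}\big(\psi_{h_k}-\inf_{X_k}\psi_{h_k}\big)\,\omega^n\leq C,$$
then $(h_k)$ is bounded.
\end{lemma}

\begin{proof}
Rescale the components of $h_k$ to have norm one, which changes $\psi_{h_k}$ by a constant. Along a subsequence they converge to matrices $h_i\neq0$. Near a general point of $X'$ the functions $\psi_{h_k}$ are bounded, so the hypothesis gives $\inf\psi_{h_k}\geq-C$. Each term of $\psi_{h_k}$ is nonpositive, hence bounded. So $(h_i)$ defines a morphism on $X'$, whose image is $X$. Since $X$ spans, each $h_i$ is invertible.
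\end{proof}

The second half of the next proof follows Berman's argument for K\"ahler--Einstein metrics \cite{Be16}.

\begin{prop}\label{prop:poly}
Suppose that $X$ is projective, that $[\omega]$ is an ample real class, and that $\bM$ has a minimizer $\varphi$. Then $G(X)$ is reductive and $(X,[\omega])$ is specially K-polystable.
\end{prop}

\begin{proof}
Embed $X$ in $\PP$ by complete linear systems, so that $[\omega]=[\omega_a]$ with all $a_i>0$, and take $\omega=\omega_a$. The elements of $G(X)$ lift to $\Gamma$.

Let $K\subset G(X)$ be the stabilizer of $\omega_\varphi$. For $g\in K$ we have $\osc\psi_g\leq2\osc\varphi$, so $K$ is compact by Lemma~\ref{lem:proper}. For any $g\in G(X)$, pull-back by $g$ changes $\bM$ by a constant, which is zero because $\inf\bM$ is finite. So $g^*\omega_\varphi$ is a minimizer. Proposition~\ref{prop:uniq} now gives $G(X)=K\exp(J\operatorname{Lie}K)$. Thus $K$ is Zariski dense, and $G(X)$ is reductive.

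Consider a special degeneration with central fiber $X'$. Write its polarization as a positive combination of sufficiently ample line bundles. After a base change, it is induced by a one parameter subgroup $\lambda$ for an embedding as above, in which $X'$ spans. Put $\lambda_s=\lambda(e^{-s})$ and $\psi_s=\psi_{\lambda_s}$. Lemma~\ref{lem:deligne} with $B=\CC$ gives, for $s\geq0$,
$$\bM(\psi_s)=c\,s\DF+O(1),\qquad\bE(\psi_s)=c's+O(1),\qquad c>0.$$
In particular $\DF\geq0$.

Suppose $\DF=0$, and add a constant so that $\varphi\geq0$. Let $(u_s^T)_{0\leq s\leq T}$ be the geodesic from $\varphi$ to $\psi_T$. Since $(\psi_s)$ is a subgeodesic, $u_s^T\geq\psi_s$. Since $\bE$ is affine along $u^T$,
\begin{equation}\label{eq:parallel}
\int(u_s^T-\psi_s)\MA(\psi_s)\leq(n+1)\big(\bE(u_s^T)-\bE(\psi_s)\big)\leq C.
\end{equation}
Fix $s$ and let $T\to\infty$. The potentials $u^T_s$ are uniformly bounded, and $\bM(u_s^T)\leq\bM(\varphi)+Cs/T$. By (K1) a subsequence converges to a minimizer $u_s\geq\psi_s$, which still satisfies the bound \eqref{eq:parallel}.

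By Proposition~\ref{prop:uniq}, $u_s=\psi_{g_s}+\varphi\circ g_s+c_s$, for a constant $c_s$ and some $g_s\in\Gamma$ preserving $X$. The element $h_s=g_s\lambda_s^{-1}$ maps $\lambda_sX$ to $X$, and
$$\psi_{h_s}\circ\lambda_s=\psi_{g_s}-\psi_s=u_s-\psi_s-c_s+O(1).$$
By Lemma~\ref{lem:proper}, $h_s$ is bounded as $s\to\infty$. A limit of $h_s$ maps $X'$ isomorphically onto $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:D}]
The condition that $mK$ be Cartier in the family is represented by a locally closed subscheme of the Hilbert scheme of Cohen--Macaulay normal varieties \cite{HK}. So a polarized $\QQ$-Gorenstein smoothing is admissible, and $X$ is a tame limit by Proposition~\ref{prop:tame}. Apply Propositions~\ref{prop:reg}, \ref{prop:uniq} and~\ref{prop:poly}.
\end{proof}

\section{CSCK metrics on the smoothings}\label{sec:csck}

Let $\varphi^\circ$ be the potential of the given metric on $X$. It minimizes $\bM$, by hypothesis or by Lemma~\ref{lem:orb}. On each smooth fiber we use the continuity path of the potential $\psi$ such that $\MA(\psi)=\mu$.

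Let $Y_j$ converge tamely to $X$. For $\delta\leq1$, a minimizer of $\bM+\delta\bD_\psi$ on $X$ satisfies $\bD_\psi\leq\bD_\psi(\varphi^\circ)$ and $\bM\leq\bM(\varphi^\circ)+\bD_\psi(\varphi^\circ)$. So its entropy is bounded independently of $\delta$. Lemma~\ref{lem:path} and a diagonal argument give $R_0$ and numbers $\delta_j$ with
\begin{equation}\label{eq:start}
\delta_j^*<\delta_j\to0,\qquad\bH(\varphi_{j,\delta_j})\leq R_0.
\end{equation}

\subsection{Proof of Theorem~\ref{th:A}}
Suppose that $(t_j,\Omega_j)\to(0,\Omega_0)$ and that no $\Omega_j$ contains a CSCK metric. Proposition~\ref{prop:forms} gives a tame sequence. By (K4), the entropy along each path is unbounded near $\delta_j^*$. So by \eqref{eq:start} it equals $R_0+\bH(\varphi^\circ)+1$ at some parameter $s_j<\delta_j$. Lemma~\ref{lem:almost} produces a minimizer on $X$ with this entropy. But $\varphi^\circ$ is the only minimizer, by Proposition~\ref{prop:uniq}. \qed

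\subsection{The slice}\label{sec:slice}
We treat Theorems~\ref{th:B} and~\ref{th:C} together. In both cases we choose globally generated line bundles $L_1,\dots,L_k$ on $Y_0$, which extend to $\cY$ and together embed $Y_0$. Their positive powers have no higher cohomology, and the first $r$ of them come from very ample bundles on $X$. The classes under study will be $\sum a_iL_i$, with $a_i\geq0$ and $a$ close to
$$a^0=(a^0_1,\dots,a^0_r,0,\dots,0),\qquad a^0_1,\dots,a^0_r>0.$$

For Theorem~\ref{th:C}, take $\cY=\cX$, $k=r=1$, and for $L_1$ a large power of $L$.

For Theorem~\ref{th:B}, take the family of \S\ref{sec:res}. Since $G(X)$ is nontrivial, $X$ is uniruled \cite{Fu}. So $H^2(\cO)$ vanishes on all nearby fibers. Hence they are projective, their K\"ahler classes are ample real classes, and line bundles extend from $Y_0$ to $\cY$. Choose ample bundles $L_1,\dots,L_r$ forming a basis of $H^2(X,\RR)$, with $\Omega_0$ in the interior of the cone they span. For each curve $C_l$, choose a bundle $L_{r+l}$ of positive degree on $C_l$ and of degree zero on the others. After twisting by $L_1$ and taking powers, these bundles have the required properties, by the base point free and Kawamata--Viehweg theorems. Add a sufficiently ample $L_k$, with coefficient $a_k=0$. By \eqref{eq:chamber}, our classes have the stated form.

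Embed $Y_0$ in $\PP$ by the complete linear systems. In the Hilbert scheme, consider the reduced locally closed stratum through $[Y_0]$ on which $mK$ is Cartier \cite{HK}. Since $R^1\varpi_*\cO_{Y_0}=0$, deformations of $Y_0$ blow down to deformations of $X$ \cite[11.4]{KM}, and the bundles $mK,L_1,\dots,L_r$ descend. So on a $\Gamma$-invariant Zariski open set the universal family is admissible, with $\cX$ its image in the first $r$ factors. We may assume that its fibers are embedded by complete linear systems.

Let $Z$ be the closure in this open set of the locus where $Y_z$ is smooth. The fibers considered in the two theorems are points of $Z$ close to $[Y_0]$. By Proposition~\ref{prop:tame}, every $(X_z,\omega_{a^0})$ is a tame limit.

The identity component of the stabilizer $\Gamma_z$ is a finite cover of $G(Y_z)$. Moreover $G(Y_z)=G(X_z)$. Indeed, a crepant partial resolution of a klt surface is determined by a subset of the finitely many exceptional divisors of discrepancy zero, so a connected group of automorphisms lifts to it. By Proposition~\ref{prop:poly}, the identity component $G$ of $\Gamma_{[Y_0]}$ is reductive.

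We now take a slice in the manner of Luna. Embed $Z$ equivariantly in some $\PP(W)$, with $[Y_0]=[w_0]$. Let $W'$ be a $G$-invariant complement of $\CC w_0+\operatorname{Lie}\Gamma\cdot w_0$, and identify it with $\{[w_0+w]:w\in W'\}$. The map $\Gamma\times_GW'\to\PP(W)$ is \'etale at the origin. Let $B$ be a $G$-invariant affine neighborhood of $0$ in $Z\cap W'$, along which this map is \'etale and on which Lemma~\ref{lem:deligne} holds. Then:
\begin{itemize}
\item every point of $Z$ near $[Y_0]$ is $\Gamma$-equivalent to a point of $B$ near $0$;
\item the points $b$ with $Y_b$ smooth are dense in $B$;
\item $\dim G_b=\dim G(X_b)$ for all $b\in B$.
\end{itemize}
Since $\bM$ is bounded below on $X$, we have $\chi_{a^0}=0$.

\begin{dfn}
The pair $(b,a)$ is \emph{polystable} if, for every one parameter subgroup $\lambda$ of $G$ such that $b'=\lim_{\tau\to0}\lambda(\tau)b$ exists, we have $\chi_a(\lambda(e^{-1}))\geq0$, with equality only if $b'\in Gb$.
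\end{dfn}

By the Hilbert--Mumford criterion, $(b,a^0)$ is polystable exactly when $Gb$ is closed.

\begin{lemma}\label{lem:git}
If $[\omega_a]$ is ample and specially K-polystable on $Y_b$, then $(b,a)$ is polystable. If $(X_b,[\omega_{a^0}])$ is specially K-polystable, in particular if it has a minimizing CSCK metric, then $Gb$ is closed.
\end{lemma}

\begin{proof}
Pull $\cY$ back by $\tau\mapsto\lambda(\tau)b$, and take the relative ample model of $\sum a_iL_i$. It lies between $\cY$ and $\cX$. So it is a special degeneration with the same $\DF$, and its central fiber is a crepant model of $X_{b'}$. Hence $\chi_a(\lambda(e^{-1}))\geq0$.

If equality holds, the central fiber is isomorphic to the general one, so $\dim G_{b'}=\dim G_b$. Orbits in the boundary of $Gb$ have smaller dimension, so $b'\in Gb$. The second statement is the case $a=a^0$, combined with Proposition~\ref{prop:poly}.
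\end{proof}

\subsection{The continuity path modulo the group}
Fix a proper continuous function $|b|\geq0$ on $B$, vanishing at $0$. For a probability measure $\nu$ on $Y_b$, put
$$N(b,\nu)=\inf_{g\in G}\big(|gb|+\Ent(g_*\nu|\mu_{gb})\big).$$
If $e^{-\eps}\nu\leq\nu'\leq e^\eps\nu$, then for every $\mu$
$$1+\Ent(\nu'|\mu)\leq\eps+e^\eps\big(1+\Ent(\nu|\mu)\big).$$
So $N$ is continuous along the continuity path.

\begin{prop}\label{prop:trap}
Put $R=\bH(\varphi^\circ)+1$. Let $(b,a)$ be close enough to $(0,a^0)$, with $Y_b$ smooth, $a_i\geq0$ and $[\omega_a]$ K\"ahler on $Y_b$. Then $N(b,\MA(\varphi_\delta))<R$ for all $\delta$ close enough to $\delta^*$.
\end{prop}

\begin{proof}
Let $(b_j,a_j)\to(0,a^0)$, and put $N_j(s)=N(b_j,\MA(\varphi_{j,s}))$.

\smallskip\noindent\emph{Claim.} If $s_j\to0$ and $N_j(s_j)$ is bounded, then $\limsup N_j(s_j)\leq\bH(\varphi^\circ)$.

\smallskip
Choose $g_j$ realizing the infimum up to $1$. Along a subsequence $g_jb_j\to b'$, and $Y_{g_jb_j}$ converges tamely to $X_{b'}$. Transport the metrics to $Y_{g_jb_j}$ by $g_j$. They have bounded entropy, and they minimize $\bM+s_j\bD_{u_j}$ for some K\"ahler potentials $u_j$. By Lemma~\ref{lem:almost}, a subsequence converges to a minimizer $\varphi$ on $X_{b'}$.

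By Lemma~\ref{lem:git}, the orbit $Gb'$ is closed. Invariant functions take the same values at $b'$ and at $0$, so $b'=0$.

By Proposition~\ref{prop:uniq}, $\omega_\varphi=g^*\omega_{\varphi^\circ}$ for some $g\in G$. Replace $g_j$ by $gg_j$. The entropies remain bounded, we still have $g_jb_j\to0$, and the limit is now $\varphi^\circ$. By Lemma~\ref{lem:almost} the entropies converge to $\bH(\varphi^\circ)$. This proves the claim.

\smallskip
By \eqref{eq:start} and the claim, $N_j(\delta_j)<R$ for large $j$. By the claim again, for large $j$ the continuous function $N_j$ does not take the value $R$ on $(\delta_j^*,\delta_j]$. So it stays below $R$ there. The sequence $(b_j,a_j)$ was arbitrary, and the proposition follows.
\end{proof}

\subsection{Construction of the metrics}\label{sec:end}
Fix $(b,a)$ as in Proposition~\ref{prop:trap}, and let $\delta_k\to\delta^*$. Write $\varphi_k=\varphi_{\delta_k}$. There are $g_k\in G$ with
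\begin{equation}\label{eq:gk}
|g_kb|+\Ent\big((g_k)_*\MA(\varphi_k)\,|\,\mu_{g_kb}\big)<R.
\end{equation}
The difference $\bM(\varphi_k)-\bM(\psi_{g_k})$ can be computed on $Y_{g_kb}$. There it is bounded, by \eqref{eq:gk} and Proposition~\ref{prop:tame}. Lemma~\ref{lem:deligne} gives
\begin{equation}\label{eq:chi}
\bM(\varphi_k)=\chi_a(g_k)+O(1).
\end{equation}
Since $\bM(\varphi_k)\leq\bM(\psi)$, the numbers $\chi_a(g_k)$ are bounded above.

\begin{prop}\label{prop:exist}
If $(b,a)$ is polystable, then $[\omega_a]$ contains a CSCK metric on $Y_b$.
\end{prop}

\begin{proof}
We first show that a subsequence of $g_kb$ converges in $Gb$. This is a form of the Hilbert--Mumford argument. Embed $B$ as a closed subset of a representation of $G$. Write $g_k=\kappa_k\exp(\xi_k)\kappa_k'$, where $\kappa_k,\kappa'_k$ lie in a maximal compact subgroup and $\xi_k$ lies in the real span of the cocharacters of a maximal torus. We may assume that $\kappa_k'b\to c\in Gb$.

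For each weight $w$ occurring in $c$ we have $w(\xi_k)\leq C$, because $g_kb$ is bounded. We also have $\chi_a(\exp\xi_k)\leq C$. These are finitely many linear inequalities, so $\xi_k$ is at bounded distance from a point $\xi_k'$ of the cone
$$\mathcal C=\{\xi:\ w(\xi)\leq0\text{ for all such }w,\ \ \chi_a(\exp\xi)\leq0\}.$$
By polystability, $\chi_a\circ\exp$ is nonnegative on the rational cone defined by the inequalities $w\leq0$. So $\mathcal C$ is a face of that cone, and spans the cocharacters of a subtorus $T$.

Take an integral $\xi$ in the relative interior of $\mathcal C$. The point $c'=\lim_{s\to\infty}\exp(s\xi)c$ is fixed by $T$, and lies in $Gb$ by polystability. Let $c_\infty$ be a limit of the bounded sequence $\exp(\xi_k')\kappa_k'b$. The $T$-invariant functions agree at $c_\infty$, $c$ and $c'$, so $c'\in\overline{Tc_\infty}$. Thus $Gb\subset\overline{Gc_\infty}\subset\overline{Gb}$, and $c_\infty\in Gb$. The first assertion follows.

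We can therefore write $g_k=h_k\sigma_k$, with $h_k$ bounded and $\sigma_k$ in the identity component $G_b^0$ of the stabilizer. Polystability, applied to $\lambda^{\pm1}$, shows that $\chi_a$ vanishes on the tori of $G_b^0$, hence on $G_b^0$. This group changes $\bM$ by a homomorphism to $\RR$, which is then bounded by Lemma~\ref{lem:deligne}. So $\bM$ is $G_b^0$-invariant.

Let $\varphi_k'$ be a potential of $(\sigma_k)_*\omega_{\varphi_k}$. By \eqref{eq:gk} it has bounded entropy on $Y_b$, and $\bM(\varphi'_k)=\bM(\varphi_k)$. Minimality of $\varphi_k$ gives $\bD_\psi(\varphi_k)\leq\bD_\psi(\varphi_k')\leq C$. So $\bH(\varphi_k)$ is bounded, and (K4) gives a CSCK metric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:B}]
By \S\ref{sec:slice}, $(\widehat X_t,\Omega)\simeq(Y_b,[\omega_a])$ with $(b,a)$ close to $(0,a^0)$. If it is specially K-polystable, apply Lemma~\ref{lem:git} and Proposition~\ref{prop:exist}. The converse is Proposition~\ref{prop:poly} for the manifold $\widehat X_t$.
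\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:C}]
Here $a=a^0$, so $\chi_a=0$. Let $b$ be close to $0$, and suppose first that $X_b$ is smooth. By \eqref{eq:chi}, $\bM(\varphi_k)\geq-C$, and hence $\delta_k\bD_\psi(\varphi_k)\leq C$. If $\delta^*$ were positive, the entropy would be bounded, against (K4). So $\delta^*=0$. For any $\varphi$ we have
$$\bM(\varphi)+\delta_k\bD_\psi(\varphi)\geq\bM(\varphi_k)\geq-C.$$
Letting $k\to\infty$, we see that $\bM$ is bounded below.

Now let $b$ be any point close to $0$, and take $b_j\to b$ with $X_{b_j}$ smooth. On $X_{b_j}$ choose a parameter $0<\delta_j<1/j$ and an element $g_j$ satisfying \eqref{eq:gk}. Along a subsequence $g_jb_j\to b'$, and $X_{b'}$ has a minimizing CSCK metric by Lemma~\ref{lem:almost}. The orbit $Gb'$ is closed by Lemma~\ref{lem:git}, and invariant functions agree at $b$ and $b'$. So $Gb'$ is the unique closed orbit in $\overline{Gb}$. It is reached from $b$ by a one parameter subgroup, which proves (2).

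If $X_b$ is specially K-polystable, then $Gb$ is closed, so $X_b\simeq X_{b'}$. The converse is Proposition~\ref{prop:poly}. On a smooth fiber, a minimizer is a smooth CSCK metric by Proposition~\ref{prop:reg}, and a polarized CSCK manifold is K-polystable \cite{BDL}. This proves (1).
\end{proof}

\begin{rmk}\label{rmk:conv}
The metrics of Proposition~\ref{prop:exist} satisfy $N\leq R$, by continuity. So as $(b,a)\to(0,a^0)$, the proof of the claim in Proposition~\ref{prop:trap} applies to them with $s_j=0$. After moving them by elements of $G$, they converge to $\varphi^\circ$. By Proposition~\ref{prop:apriori} the convergence holds in $C^\infty_{loc}(X^\circ)$. The same holds in Theorem~\ref{th:A}, with $\bH$ in place of $N$.
\end{rmk}

\section{Applications}\label{sec:appli}

Let $X=(\PP^1\times\PP^1)/\ZZ_p$, where $p=2$ or $4$ and the group rotates both factors. Let $\Omega_0$ be the class of any product of round metrics. Here $G(X)$ is a torus of dimension two. For that reason, these Del Pezzo surfaces are treated in \cite{BR} by imposing an additional symmetry on a non degenerate smoothing and on its K\"ahler classes. Neither restriction is needed.

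\begin{prop}
In any $\QQ$-Gorenstein deformation of $X$, every K\"ahler class $\Omega$ on a smooth fiber $X_t$, with $(t,\Omega)$ close enough to $(0,\Omega_0)$, contains a CSCK metric.
\end{prop}

\begin{proof}
Near each of the four singular points, the family $\cX\to B$ has the form
$$\Big\{uv=w^{dm}+\sum_{i<d}c_i(b)w^{im}\Big\}\Big/\ZZ_m,$$
in coordinates which are eigenfunctions of the compact torus of $G$. On $X$, the function $w$ is the product of the two orbifold coordinates. Its weights at the four points are $(\pm1,\pm1)$, and the weight of each $c_i$ is a positive multiple of that of $w$.

If $X_b$ is smooth, then at each of the four points some $c_i(b)$ is nonzero. Taking a term of its Taylor series, we get a regular eigenfunction on $B$ of the same weight, not vanishing at $b$. If $\lambda(\tau)b$ converges, then $\lambda$ pairs nonnegatively with all four weights, so $\lambda$ is trivial. Thus $(b,a)$ is polystable for every $a$, and Proposition~\ref{prop:exist} applies.
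\end{proof}

\end{document}
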